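# Uniqueness of tangent cones for stationary integral varifolds: everywhere in dimension two, and off codimension three in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a stationary integral 2-varifold in Euclidean space has a unique tangent cone at every point, and at infinity if it has quadratic area growth. For a stationary integral $m$-varifold, the points with more than one tangent cone form a set of Hausdorff dimension at most $m-3$. There is no assumption on multiplicity, codimension, stability or minimality.

## 1. Introduction

### Results

**Theorem A.** A stationary integral 2-varifold $V$ in an open subset of $\mathbb R^N$ has a unique tangent cone at every point. If $V$ is stationary in $\mathbb R^N$ and $\sup_r r^{-2}\|V\|(B_r)<\infty$, its tangent cone at infinity is also unique.

The second assertion contains Meeks' conjecture that a properly embedded minimal surface in $\mathbb R^3$ with quadratic area growth has a unique limit tangent cone [Me].

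**Theorem B.** Let $V$ be a stationary integral $m$-varifold in an open subset of $\mathbb R^N$, with $m\ge3$. The set of points at which $V$ has more than one tangent cone has Hausdorff dimension at most $m-3$.

Both theorems follow from a Łojasiewicz inequality. Fix a smooth $\phi$ with $\phi'<0$ on $[0,1)$, $\phi=0$ on $[1,\infty)$ and $\int_{\mathbb R^m}\phi(|X|^2)=1$. Put
$$\Theta(p,r)=r^{-m}\int\phi(|X-p|^2/r^2)\,d\|V\|.$$
A superscript $\perp$ on a vector denotes its component normal to $V$.

**Theorem C.** Given $m\ge2$, $N$ and $\Lambda$, there are a finite set $\mathcal D\subset\mathbb R$ and constants $C$ and $\gamma\in(0,1)$ with the following property. Let $V$ be a stationary integral $m$-varifold in $B_{10}\subset\mathbb R^N$ of mass at most $\Lambda$. Suppose that, for some orthonormal $v_1,\dots,v_{m-2}$,
$$\int_{B_{10}}\Big(|X^\perp|^2+\sum_j|v_j^\perp|^2\Big)d\|V\|\le\epsilon^2.$$
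Then $\operatorname{dist}(\Theta(0,1),\mathcal D)\le C\epsilon^{1+\gamma}$.

### Previous results

For stationary integral varifolds, uniqueness was known when $m=1$ [AA1], and when some tangent cone has multiplicity one and a smooth link [AA2, S1]. It fails for general stationary rectifiable varifolds [Ko].

In dimension two it was known under minimizing hypotheses; see [T, W], and [R] at infinity. Bi [Bi] recently treated minimal surfaces of density two at infinity.

In higher dimensions, Simon [S3] proved almost-everywhere uniqueness results in multiplicity-one classes. Naber and Valtorta [NV] proved that the singular strata are rectifiable, which fixes the spine of the cone almost everywhere but not its cross-section. For area-minimizing currents in any codimension, uniqueness holds $\mathcal H^{m-2}$-almost everywhere [DMS, KW].

For general stationary integral varifolds, the best bound I know on the dimension of the non-uniqueness set is $m-1$, a consequence of the recent singular set estimate [O]. Theorem B lowers this by two, and also improves the uniqueness statement of [DMS, KW] in Euclidean space.

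### Method

We follow the scheme of De Philippis, Engelstein, Spolaor and Velichkov [DESV] for the vectorial Bernoulli problem. They use quantitative splitting to reduce uniqueness at most points to a question about a low-dimensional cross-section. They then fix the cross-section using further monotone quantities built from linear combinations of the harmonic components.

Here the harmonic components are the coordinate functions on $V$. The further quantities come from their Wronskians and from convex functions of their quotients. These show that an almost invariant $V$ is described by a geodesic network of bounded complexity (Sections 3–5 and 7). A curve selection argument, in the spirit of [Ku], then gives Theorem C (Section 6). This supplies a version of the splitting lemma of [DESV, NV] with a rate (Section 2).

For exactly stationary networks, complexity bounds were proved on surfaces in [FGKN] and near a multiple line in [Bo]. The conserved tilt used in Section 5 also appears in [Bo]. We need an approximate version and prove it directly.

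### Standard facts used

We use monotonicity and compactness for stationary integral varifolds [A1, S2], the Calderón–Zygmund weak $(1,1)$ bound, and the following.

* *Stratification.* The points at which no tangent cone is invariant along an $(m-2)$-plane form a set of dimension at most $m-3$, empty if $m=2$ (see [NV]).
* *Divergence equation.* A smooth, compactly supported, mean-zero $f$ on a fixed bounded convex domain is the divergence of a smooth compactly supported $W$, with $\|W\|_{C^j}\le C\|f\|_{C^j}$ for $j=0,1$.
* *Subanalytic geometry* [DM]. Globally subanalytic families admit subanalytic selections. A bounded subanalytic curve germ $s\mapsto c(s)$, $s>0$, becomes analytic at $0$ after a substitution $s=u^b$ with $b\in\mathbb N$.

Constants, including those implied by $\lesssim$, $O(\cdot)$ and "boundedly many", depend only on $m,N,\Lambda$ unless stated otherwise.

## 2. Theorem C implies Theorems A and B

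The first variation formula gives
$$r\partial_r\Theta(p,r)=2r^{-m-2}\int|\phi'|\,|(X-p)^\perp|^2\,d\|V\|.$$
Hence
$$r^{-m-2}\int_{B_{r/4}(p)}|(X-p)^\perp|^2d\|V\|\lesssim\Theta(p,r)-\Theta(p,r/2).\tag{2.1}$$

**Lemma 2.1.** Suppose $\Theta(p,r)$ converges with error $O(|\log r|^{-1-\sigma})$, $\sigma>0$, as $r\to0$ or as $r\to\infty$. Then the corresponding tangent cone is unique.

*Proof.* Let $p=0$ and $f\in C^1_c(B_{1/4})$. By stationarity and (2.1),
$$\Big|r\partial_r\Big(r^{-m}\!\int f(X/r)\,d\|V\|\Big)\Big|=r^{-m-1}\Big|\int\nabla f(X/r)\cdot X^\perp d\|V\|\Big|\le C_f\big(\Theta(0,r)-\Theta(0,r/2)\big)^{1/2}.$$
By Cauchy–Schwarz, the integral of the right side against $dr/r$ over $2^j\le|\log r|\le2^{j+1}$ is $O(2^{-j\sigma/2})$. So the rescaled weights converge in $B_{1/4}$, and this determines the cone. ∎

Work on a compact subset of the domain and at small radii, so that Theorem C applies with a fixed $\Lambda$. Applying it to tangent cones shows that the density belongs to $\mathcal D$ outside the set in the stratification theorem.

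Fix $\Theta_0\in\mathcal D$ and put $\Phi=\Theta-\Theta_0$ and $q=2/(1+\gamma)\in(1,2)$. Fix $a_0\in(0,1)$ smaller than half of every gap of $\mathcal D$.

**Lemma 2.2 (splitting with a rate).** For $0<\rho\le1/50$ there is $c\in(0,\frac12)$ with the following property. If $0<a\le a_0$, the points $p$ of a ball of radius $r/1000$ that satisfy
$$a-ca^q<\Phi(p,\rho r)\le\Phi(p,r)\le a$$
lie within $\rho r/1000$ of an affine $(m-3)$-plane. If $m=2$, there are no such points.

*Proof.* Otherwise there are such points $p_0,\dots,p_{m-2}$, each at distance at least $\rho r/1000$ from the affine span of the preceding ones. Apply (2.1) at each $p_i$ and subtract to estimate $(p_i-p_0)^\perp$. The hypothesis of Theorem C then holds at $p_0$ and scale $r/50$, with $\epsilon^2=C_\rho ca^q$. Therefore $a/2\le\Phi(p_0,r/50)\le C'_\rho c^{1/q}a$, which is false for small $c$. ∎

*Proof of Theorems A and B.* By taking a countable union, it suffices to treat the points of density $\Theta_0$ with $\Phi(p,\bar r)\le a_0$, for a fixed $\bar r$. Put $r_j=\rho^j\bar r$ and $a_{i+1}=a_i-ca_i^q$. Then $a_i=O(i^{-1/(q-1)})$, and $1/(q-1)>1$.

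For each $p$ set $i_0=0$. Call step $j$ a *drop*, and set $i_{j+1}=i_j+1$, if $\Phi(p,r_{j+1})\le a_{i_j+1}$. Otherwise set $i_{j+1}=i_j$. Thus $\Phi(p,r_j)\le a_{i_j}$ for all $j$. If $\liminf i_j/j>0$, Lemma 2.1 gives uniqueness at $p$. For $m=2$ every step is a drop, by Lemma 2.2.

For $m\ge3$ we count as in [CN]. Fix the pattern of drops among the first $j$ steps, and cover the points with that pattern successively by balls of radii $r_i/1000$. A drop multiplies the number of balls by at most $C\rho^{-N}$. By Lemma 2.2, any other step multiplies it by at most $C\rho^{3-m}$. Here $C$ is independent of $\rho$.

So the points with $i_j\le\beta j$ are covered by $C_0(2C\rho^{3-m-N\beta})^j$ balls of radius $r_j$. For every $\beta>0$, a point of non-uniqueness has $i_j\le\beta j$ infinitely often. These points therefore form a set of dimension at most
$$m-3+N\beta+\log(2C)/|\log\rho|.$$
Let $\beta,\rho\to0$.

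At infinity, with $m=2$, Theorem C applied to a blow-down gives $\Theta(0,\infty)\in\mathcal D$. Put $\Psi(r)=\Theta(0,\infty)-\Theta(0,r)$. For large $r$, Theorem C and (2.1) give $\Psi(r)^q\lesssim\Psi(r)-\Psi(50r)$. Hence $\Psi(r)=O((\log r)^{-1/(q-1)})$, and Lemma 2.1 applies. ∎

The rest of the paper proves Theorem C. We may assume that $\epsilon>0$ is small in terms of all other constants.

## 3. Averaged links

Write $X=(x,y)\in\mathbb R^{n+1}\times\mathbb R^{m-2}$, with $v_j=\nabla y_j$. We may assume $n\ge2$. Let $\mathbb S\subset\mathbb R^{n+1}$ be the unit sphere, let $k=m-1$, and use the coordinates
$$\omega=x/|x|\in\mathbb S,\qquad t=(|x|-1,y)\in\mathbb R^k.$$
Put $\nu=|x|^{-1}\|V\|$ and $\tau^2=\sum_i|(\nabla t_i)^\perp|^2$. Let $\mathsf P$ and $\Pi$ be the projections onto the tangent plane of $V$ and onto $T_\omega\mathbb S$.

For a weight $\chi(t)\ge0$ define measures on $\mathbb S$ by
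$$\mu_\chi=\omega_*(\chi\nu),\qquad S_\chi=\omega_*(\chi\,\Pi\mathsf P\Pi\,\nu).$$
The tensor $S_\chi$ is positive semidefinite. Since $\operatorname{tr}\Pi\mathsf P\Pi=1+\tau^2$, its trace is comparable to $\mu_\chi$.

Test stationarity with $\chi(t)Y(\omega)$, where $Y$ is tangent to $\mathbb S$, and with $|x|^{-1}\sum_iW_i(\omega,t)\nabla t_i$. Using $\mathsf Pa\cdot b=a\cdot b-a^\perp\cdot b^\perp$, we get, for supports in $\{|t|<1/2\}$,
$$\Big|\int S_\chi:\nabla Y\Big|\lesssim\int(\chi+|\nabla\chi|)\,\tau\,|Y^\perp|\,d\nu,\tag{3.1}$$
$$\Big|\int\operatorname{div}_tW\,d\nu\Big|\lesssim\int\Big((|W|+|D_tW|)\tau^2+\tau\sum_i|(\nabla_\omega W_i)^\perp|\Big)d\nu.\tag{3.2}$$

Let $\Theta_*$ be the original value of $\Theta(0,1)$. By the maximal inequality, after a dilation close to the identity and a small translation in $y$, we may assume
$$\int_{|t|<\rho}\tau^2d\nu\lesssim\epsilon^2\rho^k,\qquad\nu(|t|<\rho)\lesssim\rho^k\qquad(0<\rho\le1/5).\tag{3.3}$$

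Put $r_0=10^{-4}$ and fix a smooth probability density $\chi_*$ supported in $\{|t|<r_0\}$. Then
$$\int\chi_*\,d\nu=2\pi\Theta_*+O(\epsilon^2).\tag{3.4}$$
Indeed, in the original coordinates the difference is $\int f\,d\|V\|$, where $f$ is a smooth function of $u=|x|^2/2\ge0$ and $y$, with $\int f\,du\,dy=0$. Integrating first in $u$ and then in $y$, write $f=\partial_u(2ua)+\operatorname{div}_yb$ with $a,b$ smooth and compactly supported. The tangential divergence of the field $(ax,b)$ is $f+O(|X^\perp|^2+\sum|v_j^\perp|^2)$, which proves (3.4).

For $\epsilon^{6/5}\le r\le r_0$ put
$$\epsilon_r=\epsilon r^{-1/2},\qquad\eta_r=\epsilon_r^{5/9},\qquad d_r=r\eta_r,\qquad\Sigma_r=\{\omega:\operatorname{dist}((\omega,0),\operatorname{spt}V)\le d_r\}.$$
The distance is taken in $\mathbb S\times\mathbb R^k$. The sets $\Sigma_r$ increase with $r$. We drop the index from $\eta,d,\Sigma$ when $r$ is fixed.

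**Proposition 3.1.** There are weights $\chi_r$ such that $\mu=\mu_r=\mu_{\chi_r}$ and $S=S_r=S_{\chi_r}$ have the following properties.

(a) $\operatorname{spt}\mu\subset\Sigma$, and $\mu(B(q,\rho))\approx\rho$ for $q\in\Sigma$ and $2d\le\rho\lesssim r$.

(b) If $Y$ is supported in a ball of radius $O(r)$, then
$$\Big|\int S:\nabla Y\Big|\lesssim\epsilon_r\Big(r^{-1}\!\int\chi_r|Y^\perp|^2d\nu\Big)^{1/2}+\eta^2\|Y\|_\infty\lesssim\epsilon_r\|Y\|_\infty.$$

(c) Let $r/2\le r'\le r$, let $f$ be Lipschitz on $\mathbb S$, and put $\mathfrak m=r^{-k}\nu(\omega\in\operatorname{spt}f,\ |t|\le2r)$. Then
$$|\mu_r(f)-\mu_{r'}(f)|\lesssim\epsilon^2\eta_r^{-1}\|f\|_\infty+\epsilon r\,\mathfrak m^{1/2}\operatorname{Lip}f.$$
Also $\mu_{r_0}(\mathbb S)=2\pi\Theta_*+O(\epsilon^{13/9})$.

*Proof.* We average only over those $t$ at which $V$ looks as it does at $t=0$. Define
$$h(t)=d^{-m}\sup_f\Big|\int\big(f(\omega,t'-t)-f(\omega,t')\big)\,d\nu(\omega,t')\Big|.$$
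The supremum is over smooth $f$ with $|f|\le1$ and $|\nabla f|\le1/d$, supported in some $B(q,10d)\times\{|t'|<10d\}$.

Let $E(t)=d^{-k}\int_{|t'-t|\le10d}\tau^2d\nu$. By (3.2) and Cauchy–Schwarz,
$$|\nabla h|\lesssim\min(d^{-1},d^{-3/2}E^{1/2}).$$
By (3.3), the mean of $E$ on each ball $\{|t|<\rho\}$, $\rho\le r$, is $O(\epsilon^2)$. Since $h(0)=0$, the mean of $h$ on $\{|t|<r\}$ is $O(r\epsilon d^{-3/2})=O(\eta^{3/10})$.

Call $t$ *good* if $|t|\le r$ and $h(t)\le\eta^{1/10}$. All $|t|\le6d$ are good, since there $h\lesssim\epsilon d^{-1/2}$. Let $\kappa$ be the probability density proportional to
$$(1-|t|^2/r^2)_+^2\,(1-\eta^{-1/10}h)_+.$$
The normalizing factor is comparable to $r^{-k}$.

Fix smooth probability densities $\varphi$ and $\tilde\varphi$, positive exactly on $\{|t|<3\}$ and $\{|t|<5\}$. With $\varphi_d=d^{-k}\varphi(\cdot/d)$, put
$$\chi_r=\varphi_d*\kappa,\qquad\tilde\chi_r=\tilde\varphi_d*\kappa,\qquad\mu^t=\mu_{\varphi_d(\cdot-t)}.$$
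The proofs of (a) and (b) apply equally to $\tilde\chi_r$.

Suppose $t$ is good, $(\omega,t')\in\operatorname{spt}V$ and $|t'-t|\le5d$. The lower density bound for $V$ gives a point $(\omega_1,t_1)\in\operatorname{spt}V$ within $d/10$ of $(\omega,t'-t)$. As $t_1$ is good, there is also a support point within $d/10$ of $(\omega_1,0)$. Hence $\omega\in\Sigma$.

In the same way, $\mu^t(B(q,2d))\approx d$ for good $t$ and $q\in\Sigma$. Consequently, the number $n(A)$ of $d$-balls needed to cover $A\subset\Sigma$ satisfies
$$d\,n(A)\lesssim\mu(\{\operatorname{dist}(\cdot,A)\le2d\}).\tag{3.5}$$
Since $\chi_r\lesssim r^{-k}$, balls of radius $O(r)$ have $\mu$-measure $O(r)$. By (3.5), they also have $\mu^t$-measure $O(r)$ for good $t$.

For (b), use (3.1) and
$$|\nabla\kappa|\lesssim r^{-1-k/2}\kappa^{1/2}+r^{-k}\eta^{-1/10}|\nabla h|\,1_{\rm good}.$$
The first summand gives the first term of (b), by Cauchy–Schwarz and (3.3). The second contributes at most a constant times
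$$\|Y\|_\infty\, r^{-k}\eta^{-1/10}\int_{\rm good}|\nabla h|\,(rE)^{1/2}dt\lesssim\|Y\|_\infty\,\eta^{-1/10}d^{-3/2}r^{1/2}\epsilon^2=\eta^2\|Y\|_\infty.$$

Radial fields in (b) give the usual monotonicity inequality
$$\partial_\rho\big(e^{C\rho}\rho^{-1}\operatorname{tr}S(B(q,\rho))\big)\ge-C\epsilon_r/\rho.$$
Since $\epsilon_r|\log\eta|\ll1$, this completes (a).

For (c), solve $\operatorname{div}W=\chi_r-\chi_{r'}$ in $\{|t|<2r\}$, with $|W|\lesssim r^{1-k}$ and $|DW|\lesssim r^{-k}/\eta$. Apply (3.2) to $fW$. The last assertion follows in the same way from (3.4), taking $f=1$. ∎

## 4. Tubes

Call $T\subset\Sigma\cap U$ *isolated in the open set $U$* if it is at distance at least $3d$ from $(\Sigma\cap U)\setminus T$. Test fields supported in $U$ may then be multiplied by $1_T$. In particular, the lower bound in Proposition 3.1(a) holds for $\mu\llcorner T$ on balls in $U$ centred on $T$.

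For a bivector $B$, let $K_B$ be the Killing field defined by $K_B(\omega)\cdot v=\langle B,\omega\wedge v\rangle$. Define the *flux* and a scaled norm by
$$J(T,\zeta)=\int_T\omega\wedge S\nabla\zeta,\qquad\|J\|_{q,r}=|J|+r^{-1}|q\wedge J|.$$
Then $\langle J(T,\zeta),B\rangle=\int_TS:\nabla(\zeta K_B)$.

An oriented great circle $\Gamma$ corresponds to a unit simple bivector $\xi$. Choose coordinates with $\xi=\mathbf e_1\wedge\mathbf e_2$. Write $\omega=(x_1,x_2,z)$, $\theta=\arg(x_1+ix_2)$ and $K=K_\xi$. Put
$$\mathcal E=\omega_*\big(\chi_r(\tau^2+|K^\perp|^2+|z|^2)\nu\big).$$
Where $|z|\le1/2$, the vectors $\nabla z_i$ form a uniformly nondegenerate basis of the complement of $K$ in $T_\omega\mathbb S$. Therefore
$$\mathcal E\approx\sum_i\nabla z_i\cdot S\nabla z_i+|z|^2\mu,\qquad K\cdot S\nabla\theta=\mu+O(\mathcal E).$$

Suppose $T$ is isolated in $U\subset B(q,Cr)$, $|\zeta|\lesssim1$, and $T\cap\operatorname{spt}\zeta\Subset U$. Proposition 3.1(b), applied to $\zeta K_B$ and to $\zeta^2\sum z_i\nabla z_i$, gives
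$$\|J(T,\zeta)\|_{q,r}\lesssim\epsilon_r,\tag{4.1}$$
$$|\langle J(T,\zeta),\xi\rangle|\lesssim\eta\big(r^{-1}\mathcal E(T\cap\operatorname{spt}\zeta)\big)^{1/2}+\eta^2,\tag{4.2}$$
$$\int_T\zeta^2d\mathcal E\lesssim\int_T(\zeta^2+|\nabla\zeta|^2)|z|^2d\mu+\eta\sup_T|z|.\tag{4.3}$$

An *$(\ell,w)$-tube* along $\Gamma$, centred at $q=\mathbf e_1$, is a set $T$ isolated in $\{|\theta|<\ell,\ |z|<\ell\}$ on which $|z|\le w$. We require $d\le w$, $\ell\le r$, and $\alpha:=w/\ell\le\alpha_0$ for a small constant $\alpha_0$. Its *standard cutoff* is $\zeta_0(\theta/\ell)$, where $\zeta_0$ is a fixed smooth step from $0$ to $1$ on $[-\frac14,\frac14]$.

**Lemma 4.1.** Every tube has an integer multiplicity $0\le Q\lesssim1$ with the following properties.

(i) If $a$ is continuous and supported in $[-\ell/2,\ell/2]$, then $\int_Ta(\theta)\,d\mu=Q\int a+O(\alpha^2\ell\|a\|_\infty)$.

(ii) $Q\ge1$ if and only if $T$ meets $\{|\theta|\le\ell/4\}$. In that case $T$ has points over every subinterval of $[-\ell/2,\ell/2]$ of length $\ell/10$.

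(iii) Suppose $0\le\zeta\le1$, with $\zeta=0$ near $T\cap\{\theta\le-\ell/2\}$ and $\zeta=1$ near $T\cap\{\theta\ge\ell/2\}$. Then
$$J(T,\zeta)=Q\xi+O(\alpha),\qquad\langle J(T,\zeta),\xi\rangle=Q+O(\alpha^2).$$

(iv) For the standard cutoff, there is a unit simple $\xi'$ with $\|\xi'-\xi\|_{q,\ell}\lesssim\alpha$ and $\|J-Q\xi'\|_{q,\ell}\lesssim\alpha^2$.

*Proof.* Note that $\eta\le\alpha$. Let $\tilde{\mathcal E}\gtrsim\mathcal E$ be defined using $\tilde\chi_r$. By (4.3) for this weight,
$$\tilde{\mathcal E}(T\cap\{|\theta|\le3\ell/4\})\lesssim\alpha^2\ell.$$
Applying (4.2) to functions of $\theta$, we find $F=O(1)$ such that, for $a$ supported in this range,
$$\int_Ta\,K\cdot S\nabla\theta=F\!\int a+O(\alpha^2\|a\|_{L^1}),\qquad\int_Ta\,d\mu=\int_Ta\,K\cdot S\nabla\theta+O\Big(\int_T|a|\,d\mathcal E\Big).\tag{4.4}$$
We show that $F$ is within $O(\alpha^2)$ of an integer.

Choose $|s|\le\ell/2$ with $\tilde{\mathcal E}(T\cap\{|\theta-s|<10d\})\lesssim\alpha^2d$. Let $b_d$ be a smooth probability density at scale $d$, supported in $(-d,d)$. For good $t$, put $\Omega_t=\{|\theta-s|<4d,\ |t'-t|<4d\}$ and
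$$M(t)=\int_Tb_d(\theta-s)\,d\mu^t,\qquad H(t)=d^{-m}\int_{\omega\in T,\ (\theta,t')\in\Omega_t}(\tau^2+|K^\perp|^2+|z|^2)\,d\nu.$$
Then $\int\kappa H\lesssim\alpha^2$ and $\int\kappa M=F+O(\alpha^2)$. We claim that
$$\operatorname{dist}(M(t),\mathbb Z)\lesssim H(t).\tag{4.5}$$

The argument is that of Allard's constancy lemma [A2]. Let $\mathsf N$ be the integer-valued multiplicity function of the map $(\theta,t')$ on the part of $V$ over $T$. The Jacobian of this map is $|x|^{-1}(1+O(\tau^2+|K^\perp|^2+|z|^2))$. Use (3.2) for the $t'$-components of a field $W(\theta,t')$. For its $\theta$-component, test stationarity with $W_\theta K$. After rescaling $\Omega_t$ to unit size, we obtain
$$\Big|\int\mathsf N\operatorname{div}W\Big|\lesssim H\|W\|_{C^1}.$$
Moreover, a fixed smooth average $\bar{\mathsf N}$ of $\mathsf N$ equals $M(t)+O(H)$.

Put $u=\mathsf N-\bar{\mathsf N}$. Solving the divergence equation gives $|\int uf|\lesssim H\|f\|_{C^1}$ for test functions $f$. Also $\nabla u=\operatorname{div}A+B$ for measures $A,B$ of mass $O(H)$. After mollification, $u$ is therefore the sum of $\Delta^{-1}(\operatorname{div}\operatorname{div}A+\operatorname{div}B)$ and a harmonic function. The first term is $O(H)$ both in weak $L^1$ and as a distribution. The second is then $O(H)$ in the interior, by the mean value property. Removing the mollification, $|u|\lesssim H$ on a set of positive measure. This proves (4.5).

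By (4.4) and (3.5), boundedly many $d$-balls cover $T\cap\{|\theta-s|\le d\}$. By the definition of $h$, the oscillation of $M$ over good $t$ is thus $O(\eta^{1/10})$. Some good $t$ has $H(t)\lesssim\alpha^2$, so one integer $Q$ is nearest to all the $M(t)$. Integrating (4.5) against $\kappa$ gives $F=Q+O(\alpha^2)$.

Now (i) follows from (4.4), and (ii) follows from (i) and the lower mass bound for $T$. For the standard cutoff and $i,j\ge3$, (4.4) and Cauchy–Schwarz give
$$J_{12}=Q+O(\alpha^2),\qquad J_{1i}=O(\alpha),\qquad J_{2i}=O(\alpha\ell),\qquad J_{ij}=O(\alpha^2\ell).\tag{4.6}$$
Together with (4.1) and (4.2), this gives (iii).

For (iv), normalize $(\mathbf e_1-\sum_i J_{2i}\mathbf e_i/Q)\wedge(\mathbf e_2+\sum_i J_{1i}\mathbf e_i/Q)$. If $Q=0$, then $J=0$ by (ii), and we take $\xi'=\xi$. ∎

The next lemma compares different averaging scales.

**Lemma 4.2.** Let $\epsilon^{6/5}\le R'\le R\le r_0$, $w\ge d_R$ and $(w/R')^2\le\epsilon_R$. Let $\sigma\subset\Gamma$ be an arc with $R'\lesssim|\sigma|\le5R$. Let $T$ consist of the points of $\Sigma_R$ over $\sigma$ that are within $w$ of $\Gamma$. Suppose $T$ is at distance at least $8w$ from the points of $\Sigma_R$ not within $w$ of $\Gamma$. Consider scales $r\in[R',R]$ with $r\lesssim|\sigma|$.

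All tubes with $\ell\approx r$ cut from $T\cap\Sigma_r$ have the same multiplicity $Q$, independent of $r$. There is a unit simple $\xi_\sigma=\xi+O(w/|\sigma|)$, whose circle is within $O(w)$ of every point of $\sigma$, with the following property.

Let $q\in\sigma$ and $|\zeta|\lesssim1$. Suppose that, near $T$, $\zeta$ equals constants $\zeta_-$ and $\zeta_+$ before and after an interior subarc contained in $B(q,Cr)$. Then the flux at scale $r$ satisfies
$$J_r(T,\zeta)=(\zeta_+-\zeta_-)Q\xi_\sigma+Z,\qquad|Z|\lesssim\epsilon_r,\qquad|q\wedge Z|\lesssim\epsilon.\tag{4.7}$$

*Proof.* Every tube considered has $\alpha^2\lesssim\epsilon_r$. At a fixed scale, (4.1) allows us to replace $\zeta$ by $\zeta_+-\zeta_-$ times any standard cutoff within distance $O(r)$ of $q$. The error is $O(\epsilon_r)$ in $\|\cdot\|_{q,r}$. In particular, $Q$ does not depend on the position of the tube.

Next fix a standard cutoff $\zeta$, and compare scales $r$ and $r'\in[r/2,r]$. We use Proposition 3.1(c), with $\mathfrak m\lesssim r$, cutting off test functions between distances $2w$ and $4w$ from $\Gamma$. A bump function of $\theta$ and Lemma 4.1(i) give $|Q-Q'|\lesssim\alpha^2+\epsilon_r/\eta_r\ll1$. So $Q=Q'$.

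For the mixed components, put $s=x_2/x_1$ and $u_i=z_i/x_1$, and regard $\zeta$ as a function of $s$. Then
$$J_{1i}=\int_T\zeta'\,K\cdot S\nabla u_i,\qquad J_{2i}=\int_T\zeta'\,K\cdot S(s\nabla u_i-u_i\nabla s).$$
Integrate by parts using (4.1), and use $K\cdot S\nabla s=(1+s^2)\mu+O(\mathcal E)$. This gives
$$J_{1i}=-\int_T\zeta''(1+s^2)u_i\,d\mu+O(\epsilon_r),\qquad J_{2i}=-\int_T(s\zeta''+2\zeta')(1+s^2)u_i\,d\mu+O(r\epsilon_r).$$
The two cut-off integrands have Lipschitz constants $O(r^{-2})$ and $O(r^{-1})$, and suprema smaller by a factor $w$. Proposition 3.1(c) and (4.6) therefore give $\|J_r-J_{r'}\|_{q,r}\lesssim\epsilon_r$.

Define $\xi_\sigma$ by Lemma 4.1(iv) at a scale comparable to $|\sigma|$. Sum the comparisons over dyadic scales $r_j$ from $r$ to that scale. Since $\sum\epsilon_{r_j}\lesssim\epsilon_r$ and $\sum r_j\epsilon_{r_j}\lesssim\epsilon$, we get (4.7). ∎

## 5. Bounded complexity

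Fix $r$ and put $\bar\eta=\eta|\log\eta|$.

**Proposition 5.1.** For every $p\in\mathbb S$, the set $\Sigma_r\cap B(p,r/2)$ lies within $Cr\bar\eta$ of boundedly many great circles.

Let $p=\mathbf e_1$ and use the chart $\Psi=(x_2,\dots,x_{n+1})/(rx_1)$. It sends great circles to lines, and $r\Psi$ is almost an isometry on $\Psi^{-1}(B_{100})$. We write $\Sigma$ also for its image. Put
$$\hat S_{ij}=r\,\Psi_*(x_1^2\,\nabla\Psi_i\cdot S\nabla\Psi_j).$$
This tensor is positive semidefinite and supported in $\Sigma$. The fields $rx_1^2\nabla\Psi_i$ are Killing. So Proposition 3.1 gives, in $B_{100}$,
$$g:=\operatorname{div}\hat S\ \text{ has mass at most }\eta,\qquad\operatorname{tr}\hat S(B(q,\rho))\approx\rho\quad(q\in\Sigma,\ \rho\ge3\eta).\tag{5.1}$$

### Bundles

Take orthonormal affine coordinates $(s,z)\in\mathbb R\times\mathbb R^{n-1}$ and a compact interval $I$. Let $T\subset\Sigma\cap B_{10}\cap\{s\in I\}$ be compact and at distance at least $10\eta$ from the rest of $\Sigma\cap\{s\in I\}$. Restricting measures to $T$, we have, in the interior of $I$ and for any smooth field $\mathsf k$,
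$$\frac d{ds}\,s_*(\mathsf k\cdot\hat S\mathbf e_s)=s_*(D\mathsf k:\hat S+\mathsf k\cdot g).\tag{5.2}$$
Taking $\mathsf k=\mathbf e_s$ shows that $\hat S_{ss}\llcorner T=\lambda_s\,ds$, where the measures $\lambda_s$ have mass $F+O(\eta)$. Here $F$ is their mean mass.

Call $T$ a *bundle* if $F\le F_0$ and
$$\operatorname{tr}\hat S_{zz}(B(q,10\eta))\le\delta\eta\qquad\text{for all }q\in T.\tag{5.3}$$
The constant $F_0$ is given by the next lemma and is independent of $\delta$. The small constant $\delta$ is fixed in Lemma 5.3.

**Lemma 5.2.** For a suitable $F_0$ and each $\delta>0$, the set $\Sigma\cap B_1$ is covered by at most $C(\delta)$ bundles and balls of radius $\bar\eta$.

*Proof. Annuli.* Take any point of $B_1$ as origin, and let $\mathfrak d=D^2|X|:\hat S\ge0$. Let $f$ be one-homogeneous and smooth off the origin, so that $|D^2f:\hat S|\le C_f\mathfrak d$. For a radial cutoff $\zeta$ equal to $1$ near the origin, put $H_f(\zeta)=-\int\nabla f\cdot\hat S\nabla\zeta$. By (5.1),
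$$H_f(\zeta)-H_f(\tilde\zeta)=\int(\zeta-\tilde\zeta)\,D^2f:\hat S+O_f(\eta).\tag{5.4}$$
Take $f=|X|$ and compare with a fixed outer cutoff. This gives $\mathfrak d(\bar\eta/8\le|X|\le16)\lesssim1$, and $H_{|X|}(\zeta)\lesssim1$ for every decreasing cutoff supported in $B_{16}$.

Fix $\delta_2\ll\delta_1\ll\delta$. Apart from boundedly many *exceptional* dyadic intervals, $[\bar\eta,2]$ is a union of boundedly many intervals $[a,b]$ with $\mathfrak d(a/8\le|X|\le8b)\le\delta_2$. Fix one such interval.

Choose a smooth probability density $\vartheta$ supported in $[1-2\delta_1,1+2\delta_1]$, with $\vartheta\gtrsim1/\delta_1$ on $[1-\delta_1,1+\delta_1]$. For $\rho\in[a/4,4b]$ put
$$N_f(\rho)=\rho^{-1}\int\vartheta(|X|/\rho)\,f(X/|X|)\,d\operatorname{tr}\hat S.$$
By Cauchy–Schwarz, this differs from $H_f$ of the corresponding cutoff by at most $C_{f,\delta_1}\sqrt{\delta_2}$. By (5.4), the oscillation of $N_f$ is therefore as small as we wish, and $N_{|X|}\lesssim1$.

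Apply this to a finite family of bump functions on the unit sphere, at scale $\delta_1$ and with bounded overlap, such that on each $2\delta_1$-cap one of them equals $1$. By (5.1), a point of $\Sigma$ at radius $\rho$ forces $N_f(\rho)\gtrsim1$ for a bump in its direction. Then also $N_f(a)\gtrsim1$. Thus $\Sigma\cap\{a/4\le|X|\le4b\}$ lies within angle $O(\delta_1)$ of $M_0$ rays, with $M_0$ independent of $\delta_1$. Grouping nearby rays divides it into at most $M_0$ pieces, each of aperture $O(\delta_1)$, separated by angles at least $\delta_1$.

Take the $s$-axis along one piece, and let $q$ be a point of it with $a/2\le s\le2b$. Put $\rho=|q|$. Testing on the piece with $\zeta^2z$, for a cutoff $\zeta$ of $B(q,\rho/4)$, bounds its $\hat S_{zz}$-mass in $B(q,\rho/8)$ by $C\delta_1^2\rho$.

Next test with $\zeta\,\psi((z_i-z_i(q))/\eta)\,\nabla z_i$. Here $\zeta$ is a cutoff of $B(q,\rho/8)$, and $\psi$ is bounded and nondecreasing with $\psi'=1$ on $[-10,10]$. By Cauchy–Schwarz,
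$$\eta^{-1}\hat S_{z_iz_i}(B(q,10\eta))\lesssim\delta_1+\eta.$$
So (5.3) holds, and $F\lesssim1$ by (5.1). Hence $M_0$ bundles cover $\Sigma\cap\{2a/3\le|X|\le2b\}$.

*Choice of centres.* For $q\in\Sigma\cap B_1$, let $\rho(q)$ be the supremum of $\bar\eta$ and of all radii $\rho\le1$ for which $M_0$ bundles cover $\Sigma\cap B(q,\rho)$. Choose a point $p$ with $\rho(p)$ at most twice the infimum. Delete all $q$ with $|q-p|\le10\rho(q)$, and repeat with the remaining points.

Distinct chosen points satisfy $|p-q|>5\rho(q)$. So $|p-q|$ lies in an exceptional interval for the centre $p$, since otherwise $\rho(q)\ge|p-q|/4$.

On the other hand, any set of more than $C^j$ points contains a point whose distances to the others meet $j$ different dyadic intervals. To see this, repeatedly pass to a most populous piece of one tenth of the diameter. Thus only boundedly many points are chosen.

Every $q\in\Sigma\cap B_1$ has a chosen $p$ with $|q-p|\le10\rho(q)$. It is already covered unless $|q-p|$ lies in an exceptional interval $[a,2a]$ for $p$. In that case $\rho(q)\ge a/10$, and boundedly many balls $B(q,a/20)$ cover all such points. Each of these balls has radius at most $\bar\eta$, or its intersection with $\Sigma$ is covered by $M_0$ bundles. ∎

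Proposition 5.1 now follows from the next lemma.

**Lemma 5.3.** If $\delta$ is a sufficiently small constant, each bundle lies within $C\bar\eta$ of boundedly many lines.

*Proof.* In this proof, implied constants are independent of $\delta$.

*Step 0: preliminaries.* Let $q\in T$. Apply (5.2) to all of $\hat S$ on $\{|s-s(q)|\le3\eta\}$, with $\mathsf k=f(z)\mathbf e_s$, where $f$ cuts off between $B(z(q),3\eta)$ and $B(z(q),4\eta)$. By (5.1) and (5.3), the resulting density has mean $\gtrsim1$ and variation $O(\sqrt\delta+\eta)$. So there is $c_*>0$ with
$$\lambda_s(B(z(q),4\eta))\ge2c_*\qquad\text{for a.e. }s\in I\text{ with }|s-s(q)|\le\eta.\tag{5.5}$$
Consequently $O(1+|I'|/\eta)$ balls of radius $\eta$ cover the part of $T$ over an interval $I'$. This part has mass $O(|I'|+\eta)$ and $|\hat S_{sz}|$-mass $O(\sqrt\delta(|I'|+\eta))$. If $|I|\le\eta/\sqrt\delta$, boundedly many horizontal lines suffice. Assume $|I|$ is larger and $T\neq\emptyset$.

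Let $l(s)$ and $A(s)>0$ be affine, put $\Phi=(z-l)/A$, and let $f$ be smooth and convex. The fields $A^2\nabla\Phi_i$ are Killing. Hence $\mathsf k=A^2\nabla(f\circ\Phi)$ satisfies $D\mathsf k:\hat S\ge0$. Let $Y$ be the density of $s_*(\mathsf k\cdot\hat S\mathbf e_s)$, and put $G_f=\int f(\Phi)\,d\lambda_s$. By (5.2),
$$G_f'=Y/A^2+s_*\big(f(\Phi)\,g\cdot\mathbf e_s\big),\qquad Y'\ge-s_*(|\mathsf k||g|).\tag{5.6}$$

Take first $A=1$, $l=0$ and $f=\pm z_i$. This shows that the barycentre of $\lambda_s$ is within $O(\eta)$ of an affine function, of slope at most $C_*\sqrt\delta$. From now on $l$ is this function. Call lines of slope at most $C_*\sqrt\delta$ *admissible*.

Take next $A=1$ and $f=(\eta^2+|\cdot|^2)^{1/2}$. We get a continuous convex function $G$ with
$$\int|z-l|\,d\lambda_s=G(s)+O(\eta),\qquad|G(s)-G(s')|\lesssim\sqrt\delta\,|s-s'|+\eta.\tag{5.7}$$

We prove by induction on $j$ that bundles with $F\le jc_*$ lie within vertical distance $C_j\bar\eta$ of $M_j$ admissible lines, where $C_j\ge1$. For $j=1$ they are empty, by (5.5). Only boundedly many $j$ are needed.

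For the inductive step put $w=C_{j-1}\bar\eta$ and $W=\Omega w$, where the large constant $\Omega$ is chosen below. Put $D=G+W$. By (5.5), $|z-l(s)|\lesssim D(s)$ on $T$. The line $l$ therefore handles the region $D\le2W$.

*Step 1: splitting.* Suppose that, on an interval $I'$, we have $2W\le D\le A\le LD$, with $A$ affine and $|A'|\le L$. We claim that the part of $T$ over $I'$ lies within $w$ of $M(L)$ admissible lines, where $M(L)$ is independent of $\Omega$.

On this part, $|\Phi|\lesssim1$ and $|\mathsf k|\le C_{f,L}A$. Integrate the error in $Y'$ from the end of $I'$ where $A$ is smallest. This writes $Y$ as a nondecreasing function plus $O_{f,L}(\eta A)$. By (5.6), $G_f$ is then within $O_{f,L}(\eta/W)=o(1)$ of a bounded function whose derivative changes sign at most once. Smooth functions on the range of $\Phi$ are differences of convex ones. So for every smooth $f$, $G_f$ is within $o(1)$ of a function of variation at most $C_f$.

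Cover the range of $\Phi$ by balls of radius $\delta'\ll1/L$. Take bump functions at this scale, with bounded overlap, equal to $1$ on the doubled balls. Divide $I'$ into at most $C(L)$ intervals, on each of which all the corresponding $G_f$ have essential oscillation at most $c_*$.

Over one such interval, if $\Phi(T)$ meets a ball, then (5.5) gives $G_f\ge c_*$ almost everywhere for that ball. Thus $\Phi(T)$ meets a number of balls that is bounded independently of $\delta'$.

However, $\Phi(T)$ has diameter $\gtrsim1/L$, because $G\ge D/2$ and $l$ is the barycentre up to $O(\eta)$. So $\Phi(T)$ splits into two nonempty sets at distance at least $\delta'$. Their preimages are at distance at least $c(L)W\ge10\eta$, and hence are bundles. By (5.5), each has mean mass at most $F-c_*$. The induction hypothesis proves the claim.

*Step 2: $D$ grows linearly.* By symmetry, consider the maximal interval on which $D\ge2W$ and $D$ is nondecreasing. Let $s_0$ be its left endpoint. Choose $s_0<\dots<s_h$ with $D(s_i)=2^iD(s_0)$ and $h$ maximal. Step 1, with constant $A$ and $L=2$, applies to each $[s_i,s_{i+1}]$ and to the interval after $s_h$. So we may assume $h\ge2$.

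The slopes $b_i=D(s_i)/(s_{i+1}-s_i)$ are nondecreasing, and are $O(\sqrt\delta)$ by (5.7). We show that
$$b_{h-1}\le C'b_0.\tag{5.8}$$
Here $C'$ denotes constants that may depend on $j$ and $\delta$, but not on $\Omega$. Given (5.8), convexity shows that Step 1 applies on $[s_0,s_h]$ with $A=D(s_0)+b_{h-1}(s-s_0)$. That completes the induction.

Put $\Delta=D(s_{h-1})\ge\Omega w$. By (5.7), $\Delta\lesssim\sqrt\delta$. Over $[s_{h-1},s_h]$, Step 1 places $T$ within $w$ of $C'$ admissible lines. Divide this interval into $C'$ intervals inside each of which the relation "vertical distance at most $5w$" between these lines is constant. On one of them, $I'$, the function $D$ increases by at least $\Delta/C'$. By (5.7),
$$\beta:=\Delta/|I'|\quad\text{satisfies}\quad b_{h-1}\le\beta\le C'.$$

Group the lines by the equivalence relation this generates. Over $I'$, $T$ becomes a disjoint union of $O(1)$ nonempty separated pieces $T_i$, each within $C'w$ of an admissible line $l_i$. If $F_i$ are their mean masses, then $G=\sum F_i|l_i-l|+O(C'w)$ on $I'$. For large $\Omega$ it follows that $\max|l_i'-l'|\ge\beta/C'$.

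Return to the sphere, and let $\xi_i,\xi$ correspond to $l_i,l$, oriented by increasing $s$. Then
$$\beta/C'\le\max|\xi_i-\xi|\lesssim\sqrt\delta.$$
The middle of each $T_i$ is a tube with $\ell=r|I'|/100$, $\alpha\le C'\beta/\Omega$ and $Q_i\ge1$. Let $\zeta_1(s)$ step from $0$ to $1$ in the middle thousandth of $I'$. Lemma 4.1(iii) gives
$$\sum Q_i-\langle J(T,\zeta_1),\xi\rangle=\tfrac12\sum Q_i|\xi_i-\xi|^2+O\Big(\alpha\sum|\xi_i-\xi|+\alpha^2\Big).$$
For small $\delta$ and large $\Omega$, the right side lies between $\beta^2/C'$ and $1/2$. Thus
$$\operatorname{dist}(\langle J(T,\zeta_1),\xi\rangle,\mathbb Z)\ge\beta^2/C'.$$

Over the middle of $[s_0,s_1]$, the whole of $T$ is a tube along $l$ with $\alpha\lesssim b_0\lesssim\sqrt\delta$. For the analogous step $\zeta_2$ there, Lemma 4.1(iii) gives
$$\operatorname{dist}(\langle J(T,\zeta_2),\xi\rangle,\mathbb Z)\lesssim b_0^2.$$

Finally, apply (4.3) to the part of $T$ over $(s_0,s_h)$, with a cutoff that varies in the first quarter of $[s_0,s_1]$ and the last quarter of $I'$. It gives
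$$r^{-1}\mathcal E\big(T\cap\operatorname{spt}(\zeta_2-\zeta_1)\big)\lesssim\frac{D(s_0)^2}{s_1-s_0}+\frac{\Delta^2}{|I'|}+\Delta^2+\eta\Delta\lesssim\beta^2.$$
By (4.2), the two numbers $\langle J(T,\zeta_i),\xi\rangle$ differ by $O(\eta\beta+\eta^2)=O(\beta^2/\Omega)$. For large $\Omega$ we conclude that $\beta^2\le C'b_0^2$. This proves (5.8). ∎

## 6. A finite-dimensional inequality

Fix a finite oriented graph with positive integer weights $Q_e$. Write $e^-$ and $e^+$ for the endpoints of $e$.

A *configuration* consists of points $p_v\in\mathbb S$, unit simple bivectors $\xi_e$, and numbers $\ell_e\in[-1,1]$. Let $P_e$ be the projection onto the plane of $\xi_e$. We require that $|p_{e^\pm}\wedge\xi_e|\le1/2$, and that $\ell_e$ is the oriented angle from $P_ep_{e^-}$ to $P_ep_{e^+}$. The configurations form a compact semianalytic set. Define
$$L=\sum_eQ_e\ell_e,\qquad\mathbf b_v=\sum_{e^+=v}Q_e\xi_e-\sum_{e^-=v}Q_e\xi_e,\qquad\mathbf b(A)=\sum_{v\in A}\mathbf b_v,$$
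$$o_v=\max_{e\ni v}|p_v\wedge\xi_e|,\qquad\alpha_v=\max_{e,e'\ni v}|P_e-P_{e'}|.$$
The *imbalance* $\iota$ is the least number such that
$$|\mathbf b(A)|\operatorname{dist}(A,A^c)^{1/2}\le\iota,\qquad|p_v\wedge\mathbf b_v|\le\iota,\qquad o_v(o_v+\alpha_v)\le\iota^{1.04}\tag{6.1}$$
for all vertices $v$ and all proper nonempty vertex sets $A$. Distances are between the points $p_v$.

**Lemma 6.1.** There are a finite set $\mathcal L$ and constants $C,\gamma>0$, depending on the weighted graph, such that $\operatorname{dist}(L,\mathcal L)\le C\iota^{1+\gamma}$.

*Proof.* Consider an analytic arc of configurations, parametrized by $u\in[0,u_0)$. We claim that, for small $u>0$ and with constants depending on the arc,
$$|\dot L|\lesssim\iota\,u^{-1/2}+\iota^{1.04}u^{-1}.\tag{6.2}$$

Choose an orthonormal frame $\xi_e=a\wedge b$ with $\dot a,\dot b$ normal to the plane. For an endpoint $p=p_v$, the angle $\theta=\arg(p\cdot a+i\,p\cdot b)$ satisfies
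$$|P_ep|^2\,\dot\theta=\langle\xi_e,p\wedge\dot p\rangle+\langle p\wedge\xi_e,\Upsilon_e\rangle,\qquad\Upsilon_e=(\dot P_eK_{\xi_e}(p))\wedge\xi_e.$$
Here $|P_ep|^2=1+O(o_v^2)$, and $\Upsilon_e$ does not depend on the orientation of $\xi_e$.

Analyticity gives $|\dot P_e-\dot P_{e'}|\lesssim|P_e-P_{e'}|/u$. So the $\Upsilon_e$ at one vertex differ by $O(\alpha_v/u)$. Summing over the ends of all edges gives
$$\dot L=\sum_v\langle\mathbf b_v,p_v\wedge\dot p_v\rangle+O\Big(\sum_v\big(|p_v\wedge\mathbf b_v|+o_v(o_v+\alpha_v)/u\big)\Big).$$

Choose $j_0\ge1$ so that two arcs $p_v$ with the same $j_0$-jet coincide. Let $p_v^j$ be the Taylor polynomial of degree $j$ for $j<j_0$, and let $p_v^{j_0}=p_v$. Then $p_v\wedge\dot p_v$ is the sum over $1\le j\le j_0$ of
$$p_v^j\wedge\dot p_v^j-p_v^{j-1}\wedge\dot p_v^{j-1}.$$
This term is $O(u^{j-1})$ and is the same for all vertices in a class $A$ with a common $j$-jet. Either $A$ is the whole vertex set and $\mathbf b(A)=0$, or $\operatorname{dist}(A,A^c)\gtrsim u^j$ and $|\mathbf b(A)|\lesssim\iota u^{-j/2}$. This proves (6.2).

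The range of $L$ is a finite union of compact intervals. On it, $\iota_*(\lambda)=\min\{\iota:L=\lambda\}$ is subanalytic. Fix $\lambda_0$ and a one-sided neighbourhood of it contained in the range. A subanalytic selection of minimizers gives an analytic arc with $L=\lambda_0\pm u^b$ and $\iota=\iota_*(L)$.

By (6.2), $u^b\lesssim\iota u^{1/2}+\iota^{1.04}$. Thus at each $u$, either $u^{b-1/2}\lesssim\iota$ or $u^b\lesssim\iota^{1.04}$. Hence $|\lambda-\lambda_0|\le C\iota_*(\lambda)^{1+\gamma}$ near $\lambda_0$, for some $\gamma>0$. Finitely many such neighbourhoods cover the range. ∎

## 7. Proof of Theorem C

We construct a configuration, on a graph of bounded size with bounded weights, such that for some constant $c>0$,
$$\iota\lesssim\epsilon,\qquad|L-2\pi\Theta_*|\lesssim\epsilon^{1+c}.\tag{7.1}$$
Only finitely many weighted graphs can occur, so Lemma 6.1 then proves Theorem C.

### 7.1. A tree of balls

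A *node* $\mathsf n$ has a centre $p$ and a scale $R$. The root has scale $r_0$, and all balls about its centre are understood to be $\mathbb S$. A node with $R<\epsilon^{1.1}$ is a *leaf*.

Consider a node that is not a leaf. By Proposition 5.1, $\Sigma_R\cap B(p,10R)$ lies within $w=R\epsilon_R^{0.55}$ of at most $M$ great circles, where $M$ is a constant. Put $\lambda=\epsilon^{1/(1000(M+1))}$.

Suppose that a subset of $\Gamma\cap B(p,20R)$ of length $\lambda R$ lies within $10w$ of another of the circles, $\Gamma'$. The component of $\Gamma$ normal to the plane of $\Gamma'$ has the form $a\cos\theta+b\sin\theta$. So all of $\Gamma\cap B(p,20R)$ lies within $Cw/\lambda$ of $\Gamma'$. In this case discard $\Gamma$ and replace $w$ by $Cw/\lambda$.

After at most $M$ such steps, there is a set $Z$ of bounded cardinality outside whose $\lambda R$-neighbourhood the circles are $10w$ apart in $B(p,20R)$. For the root, add to $Z$ points at spacing $r_0/2$ along every circle.

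By pigeonholing, choose $R'\in[1000\lambda R,C\lambda R]$ so that no distance from a point of $Z$ to another point of $Z$, or to a circle, lies in $[R'/200,100R']$. Replace $Z$ by a maximal $R'$-separated subset. Then:

* the points of $Z$ are $100R'$ apart;
* each circle passes within $R'/100$ of a given point of $Z$, or stays $100R'$ away from it;
* the circles are $10w$ apart in $B(p,20R)$ outside the $R'/100$-neighbourhood of $Z$.

We have $d_R\le w\le R\epsilon_R^{0.55}\epsilon^{-0.001}$, $R'\ge\epsilon^{0.001}R$ and $\epsilon_R\le\epsilon^{0.45}$. Therefore
$$(w/R')^2\le\epsilon^{0.04}\epsilon_R,\qquad R\,(w/R')^2\le\epsilon^{1.04}.\tag{7.2}$$

Choose a ball $B_{\mathsf n}$ about $p$, with radius in $[R,2R]$, whose boundary is at least $10c_1R$ from $Z$. Here $c_1\le1/100$ is a constant. For a leaf take $B_{\mathsf n}=B(p,R)$. The *children* of $\mathsf n$ have scale $R'$ and centres $Z\cap B_{\mathsf n}$. The *zone* $U_{\mathsf n}$ is the $c_1R$-neighbourhood of $\partial B_{\mathsf n}$. The tree has bounded depth and bounded size.

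### 7.2. Edges and vertices

For each non-leaf $\mathsf n$, take the arcs in which its circles meet $B_{\mathsf n}$ minus the balls of its children. Orient them arbitrarily. Prolong each end by $2c_1$ times the scale of the node on whose boundary it lies.

By (7.2), Lemma 4.2 applies to the prolonged arcs and gives $Q_e$ and $\xi_e$. The arcs with $Q_e\ge1$ are the *edges of $\mathsf n$*. By Lemma 4.1(ii), the others have empty tubes over the arcs themselves.

Each leaf supplies one vertex, placed at its centre. All edges ending on its boundary are attached to it. At this vertex $o_v\lesssim\epsilon^{1.1}$, so the last two conditions of (6.1) hold with $\iota\lesssim\epsilon$.

Now let $\mathsf n$ be neither the root nor a leaf. Let $w^*$ be its parent's width, and put $\bar w=\max(w,w^*)$. Applying (7.2) to both nodes gives
$$\bar w^2/R\le\epsilon^{1.04}.\tag{7.3}$$

A point of $\Sigma_R\cap U_{\mathsf n}$ is within $w^*$ of exactly one parent circle $\Gamma^*$, and within $w$ of exactly one circle $\Gamma$ of $\mathsf n$. Near that point, the points of $\Sigma_R$ with these two properties form a tube along $\Gamma^*$ with $\ell=c_1R/4$. By Lemma 4.1(ii), this tube contains two points at distance $\gtrsim R$. Hence $\Gamma$ and $\Gamma^*$ are $O(\bar w)$-close throughout $B(p,10R)$. In particular, both cross the zone almost radially.

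Thus $\Sigma_R\cap U_{\mathsf n}$ has two partitions: into the tubes of the ends of parent edges, and into the tubes of the ends of edges of $\mathsf n$. Link two ends if their tubes intersect. The classes of the resulting equivalence relation are the *vertices of $\mathsf n$*.

Let $T_v$ be the union of the tubes in the class $v$. It lies within $O(\bar w)$ of any circle $\Gamma_v$ of the class. It is a union of cells of each partition, so distinct sets $T_v$ are at least $8\bar w$ apart.

Take a radial cutoff $\psi^0$ about $p$, with gradient $O(1/R)$, that falls from $1$ to $0$ in the middle half of the zone. Near $T_v$, let $\psi_{\mathsf n}$ be $\psi^0$ composed with the nearest-point projection to $\Gamma_v$. On the rest of $\Sigma_R$ let $\psi_{\mathsf n}=\psi^0$.

Since $|\psi_{\mathsf n}-\psi^0|\lesssim\bar w/R$, the separation of the $T_v$ gives $\operatorname{Lip}\psi_{\mathsf n}\lesssim1/R$ on $\Sigma_R$. So $\psi_{\mathsf n}$ extends to a function with the same bound, supported in $B(p,3R)$. For leaves put $\psi_{\mathsf n}=\psi^0$, and for the root put $\psi_{\mathsf n}=1$.

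Place $p_v$ on $\Gamma_v$ at the point where a sharp step has the same integral across the zone as $\psi^0|_{\Gamma_v}$. This defines the configuration.

At these vertices $o_v\lesssim\bar w$ and $\alpha_v\lesssim\bar w/R$, so (7.3) gives the third condition of (6.1). Compute $J_R(T_v,\psi_{\mathsf n})$ using each of the two partitions, and apply (4.7) to every end. Subtracting the two results gives
$$|\mathbf b_v|\lesssim\epsilon_R,\qquad|p_v\wedge\mathbf b_v|\lesssim\epsilon.\tag{7.4}$$
This includes the second condition of (6.1).

### 7.3. Balance of clusters

Let $\mathsf n$ be a non-leaf, let $z$ be the centre of a child, and let $5R'\le r\le c_1R/2$. Suppose no point of $Z$ has distance in $[r/10,10r]$ from $z$. Let $A$ consist of the vertices of the children centred in $B(z,r)$ and of their descendants. Then
$$|\mathbf b(A)|\lesssim\epsilon_r.\tag{7.5}$$

To see this, let $\zeta$ cut off between $B(z,r)$ and $B(z,2r)$. By (4.1), $J_r(\Sigma_r,\zeta)=O(\epsilon_r)$. The set $\Sigma_r\cap\operatorname{spt}\nabla\zeta$ is partitioned by tubes of edges of $\mathsf n$ of length $\gtrsim r$. Near the ends of these edges, $\zeta$ is $1$ if the end is attached to $A$, and $0$ otherwise. By (4.7), the flux is $\mathbf b(A)+O(\epsilon_r)$, which proves (7.5).

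Taking $r=5R'$ shows that the bound $|\mathbf b_v|\lesssim\epsilon_R$ of (7.4) also holds for a leaf of scale $R$.

Now let $A$ be any vertex set with $s=\min(r_0,\operatorname{dist}(A,A^c))>0$. Call a node *large* if its scale is at least $s/10$, and *small* otherwise. Each vertex of a large node contributes $O(\epsilon/\sqrt s)$ to $\mathbf b(A)$.

Every other vertex belongs to, or descends from, a small child of a large node. For each such large node, group its children into clusters as in (7.5), as follows. If $s\le CR'$, take $r=5R'$, so that each cluster is a single child. Otherwise, for $C$ large enough, pigeonholing gives $r\in[cs,c_1s/20]$ with $r\ge5R'$ such that no two points of $Z$ have distance in $[r/10,10r]$.

In both cases $r\gtrsim s$, and the vertex set of each cluster has diameter less than $s$. So it is contained in $A$ or disjoint from $A$. Summing (7.5) gives $|\mathbf b(A)|\lesssim\epsilon/\sqrt s$. Hence $\iota\lesssim\epsilon$.

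### 7.4. The length

We use a consequence of Taylor's formula. Suppose two consistently oriented great circles are $O(w)$-close along an arc of length $l$, where $w\le l\le1$. Then, within distance $O(w)$ of that arc, their angle coordinates differ by a constant plus $O(w^2/l)$.

Let $\mathsf n$ be a non-leaf, and put $\psi=\psi_{\mathsf n}-\sum\psi_{\mathsf n'}$, the sum running over its children. On $\Sigma_{R'}$, the function $\psi$ is supported in the tubes of the prolonged edges of $\mathsf n$. Fix such an edge $e$, and let $\theta$ be the angle coordinate of the circle containing its arc.

Consider an end of $e$ at a non-leaf vertex $v$ of scale $R_v$. There $\psi$ is a function of the angle along $\Gamma_v$, measured from $p_v$. Replacing this angle by $\theta-\theta(p_v)$ changes $\psi$ by $O(\bar w^2/R_v^2)$ on a set of mass $O(R_v)$. By (7.3), the integral changes by $O(\epsilon^{1.04})$. An end at a leaf involves only mass and length $O(\epsilon^{1.1})$.

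Now apply Lemma 4.1(i) on pieces of length comparable to $R'$. By (7.2) and the choice of $p_v$, the $\mu_{R'}$-integral of $\psi$ over the tube of $e$ is
$$Q_e\big(\theta(p_{e^+})-\theta(p_{e^-})\big)+O(\epsilon^{1.04})=Q_e\ell_e+O(\epsilon^{1.04}).$$
The last equality compares $\theta$ with the angle coordinate of $\xi_e$ in the same way. Therefore
$$\mu_{R'}(\psi_{\mathsf n})=\sum_{\mathsf n'}\mu_{R'}(\psi_{\mathsf n'})+\sum_{e\text{ of }\mathsf n}Q_e\ell_e+O(\epsilon^{1.04}).\tag{7.6}$$

It remains to change the scale on the left from $R'$ to $R$. For a non-root node and $r\le R$, (3.3) and the mass bound for $V$ give $\mathfrak m\lesssim\min(1,R^mr^{1-m})$ in Proposition 3.1(c). Thus $\mathfrak m^{1/2}\lesssim R^{1/(2m)}(R/r)^{1/2}$. Summing over dyadic scales, and using $R\lesssim\lambda$, we get
$$|\mu_R(\psi_{\mathsf n})-\mu_{R'}(\psi_{\mathsf n})|\lesssim\epsilon^{13/9}+\epsilon\lambda^{1/(2m)}.\tag{7.7}$$
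For the root, $\psi_{\mathsf n}=1$ and the second term is absent.

Sum (7.6) and (7.7) over the tree. Each leaf contributes $O(\epsilon^{1.1})$, and $\lambda$ is a fixed power of $\epsilon$. Hence $\mu_{r_0}(\mathbb S)=L+O(\epsilon^{1+c})$. With Proposition 3.1(c), this proves (7.1) and Theorem C. ∎
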